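\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[centering,text={15.5cm,22cm}]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fJ}{\mathfrak J}
\newcommand{\fX}{\mathfrak X}
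\newcommand{\fp}{\mathfrak p}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NE}{NE}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\Lift}{Lift}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spe}{sp}

\begin{document}

\title[Looijenga's conjecture in every characteristic]
{Mirrors of log Calabi--Yau surfaces over the integers and Looijenga's conjecture in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In characteristic zero, Gross, Hacking and Keel proved that the mirror family of a Looijenga pair is a formal smoothing, and deduced Looijenga's conjecture on cusp singularities. We remove the hypothesis on the characteristic from both theorems. The mirror family, which is defined over the integers, has smooth generic fibre modulo every prime. A cusp singularity over any algebraically closed field is smoothable if and only if its dual cycle is an anticanonical divisor on a rational surface. In that case it is smoothable over every complete discrete valuation ring with the given residue field.
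\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection{The main theorems}

Throughout, $k$ is an algebraically closed field of arbitrary characteristic. A \emph{Looijenga pair} $(Y,D)$ consists of a smooth projective rational surface $Y$ and an anticanonical cycle of rational curves $D=D_1+\dots+D_n$.

We first recall the mirror family of Gross, Hacking and Keel \cite{GHK}. Let $(Y,D)$ be a complex Looijenga pair, and let $B(\ZZ)$ be the set of integral points of its tropicalization. We identify curve classes with elements of $\Pic Y$. Fix a strictly convex rational polyhedral cone containing the effective classes, and let $P$ be its monoid of integral points. Counts of broken lines define a multiplication rule
\begin{equation}\label{mult}
\vartheta_{q_1}\vartheta_{q_2}=\sum_{q\in B(\ZZ)}\sum_{\beta\in P}
\alpha^\beta_{q_1q_2q}\,z^\beta\vartheta_q .
\end{equation}
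The constants $\alpha^\beta_{q_1q_2q}$ are integers. Hence for any ring $\Lambda$ and any ideal $I\subset P$ with finite complement we obtain an algebra
\[
A_I=\bigoplus_{q\in B(\ZZ)}R_I\,\vartheta_q
\qquad\text{over}\qquad R_I=\Lambda[P]/I .
\]
These algebras form a flat formal family over $\Spf\Lambda[[P]]$. For $n\ge3$ its central fibre is the $n$-vertex $\mathbb V_n$, the cycle of $n$ coordinate planes in $\mathbb A^n_\Lambda$. The singular locus of the family is defined by the Fitting ideals $\Fitt_2\Omega_{A_I/R_I}$.

\begin{theorem}\label{main1}
Let $\Lambda$ be a Noetherian integral domain. The $R_I$-algebras $A_I$ are finitely generated, and there is a nonzero series $\delta\in\Lambda[[P]]$ whose image in $A_I$ lies in $\Fitt_2\Omega_{A_I/R_I}$ for every $I$. In particular, over a field of any characteristic the mirror family has smooth generic fibre in the sense of \cite[Definition 4.2]{GHK}.
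\end{theorem}

For an algebraically closed field of characteristic zero this is the smoothness assertion of \cite[Theorem 0.1]{GHK}. Integrality of the structure constants is known: it follows from the positivity theorem of \cite{GHKK}, and Keel and Yu \cite{KY} construct the algebra directly over $\ZZ$ in the affine case. The new assertion is that there is no prime of bad reduction. For positive pairs, whose complex mirror families were determined by Lai and Zhou \cite{LZ}, the same holds for the algebraic family (Corollary \ref{positive}).

Our second theorem concerns cusps. A \emph{cusp} over $k$ is a complete normal local $k$-algebra $\cA_0$ of dimension two, with residue field $k$, such that the exceptional curve of the minimal resolution is a cycle of rational curves. This cycle has a \emph{dual cycle}, recalled in \S\ref{cuspsection}. Let $V$ be a complete discrete valuation ring with residue field $k$ and uniformizer $t$. A \emph{smoothing of $\cA_0$ over $V$} is a flat complete Noetherian local $V$-algebra $\cA$ with $\cA/t\cA\cong\cA_0$, such that the second Fitting ideal of the module of continuous differentials of $\cA/V$ contains a power of $t$.

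\begin{theorem}[Looijenga's conjecture in every characteristic]\label{main2}
For a cusp $\cA_0$ over $k$ the following are equivalent.
\begin{enumerate}
\item The dual cycle is the boundary of a Looijenga pair over $k$, or equivalently over $\CC$.
\item The cusp has a smoothing over every complete discrete valuation ring with residue field $k$.
\item There are a complete Noetherian local ring $\cA$ and a non-zero-divisor $t\in\cA$ such that $\cA/t\cA\cong\cA_0$ and $\cA[1/t]$ is regular.
\end{enumerate}
\end{theorem}

By the Jacobian criterion, a smoothing over any one $V$ gives (3). Thus smoothability depends only on the self-intersection numbers of the cycle. It does not depend on the characteristic, or on whether one smooths in equal or in mixed characteristic.

Over $\CC$, Looijenga \cite{L81} proved that (1) is necessary by deforming Inoue surfaces, and conjectured that it is sufficient. Friedman and Miranda \cite{FM83} reduced the conjecture to the construction of certain normal crossing surfaces. It was proved in \cite[Theorem 0.5]{GHK}, and again by Engel \cite{En18}. These arguments are complex analytic, as are the later studies of smoothing components by Engel and Friedman \cite{EF} and by Park and Shin \cite{PS}. In characteristic $p$, Kawakami and Takamatsu \cite{KT} recently showed that cusps are Frobenius liftable. We know of no earlier form of Theorem \ref{main2} outside characteristic zero.

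Neither direction is a formal consequence of the complex case. Spreading out a complex smoothing loses a finite set of primes which depends on the cusp. Conversely, if one lifts a smoothing from characteristic $p$ to characteristic zero, there is no evident reason for the lifted family to contain a cusp.

\subsection{Outline of the proof}

Theorem \ref{main1} and the implication (1)$\Rightarrow$(2) both come from one identity, Theorem \ref{identity}. It writes a nonzero series $\delta$ on the base in terms of the equations of the mirror family and their Jacobian minors, and it is homogeneous for the torus action on the family. To prove it we follow \cite[\S4]{GHK} and compare the family with a Mumford degeneration along the Gross--Siebert locus. We make the comparison through the expansions of the theta functions, so that it holds over $\Lambda$.

Homogeneity allows us to put $z^{[D_i]}=1$ in the identity for any negative definite set of components of $D$. Doing this for the exceptional curves of a toric blow-up gives Theorem \ref{main1}. Doing it for all of $D$ gives a smoothing of the dual cusp, on the module of \emph{infinite} sums of theta functions. The analytic convergence estimates of \cite[\S7]{GHK} are not needed, even over $\CC$.

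For (3)$\Rightarrow$(1) we have neither Inoue surfaces nor semistable reduction at our disposal. We use instead a dlt modification of the threefold $\Spec\cA$, which exists in all characteristics by work of Koll\'ar. Its special fibre is not reduced, and its components are not known to be normal. We show that the dual complex is nevertheless a sphere with an integral affine structure. We then lift each component \emph{separately} to characteristic zero and take a cyclic cover there. The resulting complex surfaces can be assembled into a normal crossing surface to which the criterion of Friedman and Miranda applies.

\subsection{Further directions}

We do not determine the discriminant of the mirror family, or the smoothing components of a cusp in characteristic $p$. Over $\CC$, the number of components of a given deformation type is the order of a finite group of characters \cite[Theorem II]{PS}, provided the dual cycle has at least four components. It would be interesting to know what happens when $p$ divides this order.

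\section{Basics}

\subsection{Looijenga pairs}

A \emph{cycle} on a smooth surface is a nodal curve $D=D_1+\dots+D_n$ which is either a rational curve with one node or a closed chain of $n\ge2$ smooth rational curves. Its \emph{type} is the cyclic sequence $(d_1,\dots,d_n)$, where $d_i=-D_i^2$ if $n\ge2$ and $d_1=2-D_1^2$ if $n=1$. Its \emph{tropicalization} $B$ is glued from unimodular cones $\langle v_i,v_{i+1}\rangle$. The integral affine structure across the ray $\rho_i=\RR_{\ge0}v_i$ is given by
\begin{equation}\label{fanrel}
v_{i-1}+v_{i+1}=d_iv_i .
\end{equation}
A \emph{corner blow-up} blows up a node and adds the exceptional curve to the cycle. It subdivides one cone and leaves $B$ unchanged.

A \emph{toric model} of a Looijenga pair is a birational morphism to a smooth toric surface which maps $D$ isomorphically to the toric boundary. Every Looijenga pair has one after some corner blow-ups \cite[Proposition 1.3]{GHK}. The proof given there uses only adjunction and the classification of minimal rational surfaces, so it is valid over $k$.

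\begin{lemma}\label{types}
The set of types of Looijenga pairs over $k$ is independent of $k$.
\end{lemma}

\begin{proof}
Make corner blow-ups to obtain a toric model. Over the second field, take the toric surface with the same fan and blow up the same number of points on each boundary component. The boundary has the same type, so the corner blow-ups can be undone.
\end{proof}

\begin{lemma}\label{rational}
Let $S$ be a smooth projective surface over $k$, and let $\Theta\in|-K_S|$ be a reduced curve containing a cycle. Then $S$ is rational and $\Theta$ is connected.
\end{lemma}

\begin{proof}
The surface is birationally ruled. If the base had positive genus, the cycle would lie in a fibre, but the fibres are trees. So $S$ is rational, and $H^1(\cO_S(-\Theta))=H^1(\cO_S)^*=0$.
\end{proof}

The next lemma is close to the lifting theorem for globally $F$-split surfaces of Bernasconi, Brivio, Kawakami and Witaszek \cite{BBKW}. We prove it using the period point of \cite{L81,GHK15}.

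\begin{lemma}\label{lifting}
Let $(S,\Theta)$ be a Looijenga pair over $k$. Let $Z_1,\dots,Z_s$ be $(-2)$-curves disjoint from $\Theta$ whose classes are linearly independent. There are a complex Looijenga pair $(S_\CC,\Theta_\CC)$ of the same type and an isometry $\Pic S\cong\Pic S_\CC$ which matches the boundary components and takes each $Z_i$ to the class of a $(-2)$-curve disjoint from $\Theta_\CC$.
\end{lemma}

\begin{proof}
By the Lefschetz principle it suffices to find such a pair over some field of characteristic zero. So suppose that $k$ has positive characteristic. After corner blow-ups, which we undo at the end, $S$ is obtained from a toric surface $\bar S$ by successively blowing up smooth points $x_1,\dots,x_\ell$ of the boundary. Let each $x_j$ vary in its one-dimensional torus orbit over the Witt ring $W(k)$. This gives a family of Looijenga pairs over $\TT=\mathbb G_{m,W(k)}^\ell$. It has constant boundary $\Theta$ and constant Picard lattice $\Pic\bar S\oplus\bigoplus\ZZ E_j$.

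Let $\alpha=\bar\alpha-\sum a_jE_j$ be orthogonal to the components of $\Theta$. Its restriction to $\Theta$ is the element $\bar\alpha|_\Theta(-\sum a_jx_j)$ of $\Pic^0\Theta=\Gm$. As a function on $\TT$, this is a constant times $\prod x_j^{\pm a_j}$, with signs depending only on $j$. If all $a_j$ vanish then $\alpha=0$, since the toric boundary generates $\Pic\bar S$. Therefore the map $\TT\to\Gm^s$ defined by the classes $Z_i$ is a translate of a surjective homomorphism of tori. In particular its fibre over $1$ is flat over $W(k)$. This fibre contains the point corresponding to $S$, so that point lifts to a point of the fibre over a finite extension of $W(k)$.

Let $\alpha$ be one of the classes $Z_i$ on the generic fibre of this lift. Then $\alpha|_\Theta$ is trivial, and $\chi(\alpha+K)=0$. Suppose $H^0(\alpha)=0$. The sequence
\[
0\to\cO(\alpha+K)\to\cO(\alpha)\to\cO_\Theta\to0
\]
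gives $H^0(\alpha+K)=0$ and $H^1(\alpha+K)\ne0$. Hence $H^0(-\alpha)=H^2(\alpha+K)^*\ne0$. By specialization $-Z_i$ would be effective on $S$, which is absurd. So $\alpha$ is effective. A divisor in this class specializes to $Z_i$, the only member of $|Z_i|$. It is therefore a smooth rational curve disjoint from the boundary.
\end{proof}

\subsection{Cusp singularities}\label{cuspsection}

Let $D$ be a negative definite cycle. Extend the $d_i$ periodically and solve \eqref{fanrel} in $M=\ZZ^2$, starting from a basis. The cones $\langle v_i,v_{i+1}\rangle$, $i\in\ZZ$, form a fan with support $C\cup\{0\}$, where $C$ is an open strictly convex cone. Its boundary rays are irrational, and lie on the eigenlines of the hyperbolic matrix $T\colon v_i\mapsto v_{i+n}$. With $\Gamma=\langle T\rangle$ we have $B\setminus\{0\}=C/\Gamma$.

The triple $(M,C,\Gamma)$ is unchanged by corner blow-ups. It determines a unique \emph{minimal} type, meaning one with all $d_i\ge2$. Two minimal cycles are \emph{dual} if their triples are dual. See \cite[Example 1.10 and \S7.1]{GHK}.

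Let $k[[C\cap M]]$ be the ring of all formal sums of monomials $z^q$ with $q\in(C\cap M)\cup\{0\}$. The following description is classical over $\CC$ \cite{Fr90}. Sch\"uller \cite{Sch} shows that tautness passes from $\CC$ to all but finitely many characteristics. We need every characteristic, so we include a proof.

\begin{proposition}\label{taut}
Let $\cA_0$ be a cusp over $k$ with exceptional cycle $E$, and let $(M,C,\Gamma)$ be the triple of the dual cycle. Then $\cA_0\cong k[[C\cap M]]^\Gamma$. Moreover $K+E\sim0$ on the minimal resolution, so $\cA_0$ is Gorenstein and log canonical.
\end{proposition}

\begin{proof}
Let $\fX$ be the formal completion of the minimal resolution along $E$, so that $\cA_0=H^0(\fX,\cO_\fX)$. The type $(d_i)$ of $E$ has all $d_i\ge2$ and some $d_i\ge3$. If $\cL$ is a line bundle on $E$ of multidegree zero, then
\begin{equation}\label{vanishing}
H^1(E,\cL(-lE))=0\qquad(l\ge1).
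\end{equation}
Indeed $\omega_E$ is trivial, and $\cL^{-1}(lE)$ has degree $l(2-d_i)$ on $E_i$, so it has no sections. By \eqref{vanishing} a trivialization of $\omega_E=\cO(K+E)|_E$ extends to $\fX$. This proves the last assertion.

Let $\tilde\fX\to\fX$ be the \'etale $\Gamma$-cover on which $E$ becomes an infinite chain $\tilde E=\sum_{i\in\ZZ}E_i$. Let $u_i\in M^*$ be the vectors of the fan of $E$. They lie in the open cone dual to $C$. For $q\in M$, the line bundle $\cL_q=\cO(-\sum\langle q,u_i\rangle E_i)$ has degree zero on each $E_i$, by \eqref{fanrel}. A \emph{frame} is a system of generators $z^q$ of the $\cL_q$ with $z^{q+q'}=z^qz^{q'}$. We construct a $\Gamma$-invariant frame.

Over $\tilde E$ frames exist and form a torsor under $M^*\otimes k^\times$. The generator of $\Gamma$ acts on this torsor by an affine map with linear part $T^{\pm1}$. Since $\det(T-1)\ne0$ and $k^\times$ is divisible, there is a fixed point.

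Now suppose given an invariant frame over $l\tilde E$. Its local extensions to $(l+1)\tilde E$ form an equivariant torsor under $M^*\otimes\cO_{\tilde E}(-l\tilde E)$. This descends to a torsor on $E$ under $\mathcal F(-lE)$, where $\mathcal F$ is the flat bundle defined by the representation $M^*\otimes k$ of $\Gamma$. That representation is triangularizable, so $\mathcal F$ is an extension of line bundles of multidegree zero. By \eqref{vanishing} the torsor is trivial. In the limit we obtain an invariant frame on $\tilde\fX$.

The $z^q$ define an equivariant morphism from $\tilde\fX$ to the formal completion, along its boundary, of the toric surface with rays $\RR_{\ge0}u_i$. Consider the chart obtained by removing all components except $E_i$ and $E_{i+1}$. There the morphism is given by local equations $x,y$ of $E_i,E_{i+1}$. The function $y$ on $E_i$ has a simple zero at one node and a simple pole at the other, and likewise for $x$ on $E_{i+1}$. So the morphism is an isomorphism modulo the non-zero-divisor $xy$, and hence is an isomorphism.

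A function on this chart is a series $\sum c_qz^q$, supported where $\langle q,u_i\rangle$ and $\langle q,u_{i+1}\rangle$ are non-negative, with only finitely many terms on which the smaller of the two is below any given bound. A global function is therefore supported on $\overline C\cap M=(C\cap M)\cup\{0\}$, and on this set the finiteness conditions are automatic. Thus $H^0(\tilde\fX,\cO)=k[[C\cap M]]$. Now take invariants.
\end{proof}

\section{The mirror family over the integers}

In this section and the next, $(Y,D)$ is a complex Looijenga pair.

\subsection{Broken lines and weights}\label{brokensection}

By \cite[Theorem 2.34]{GHK}, the constant $\alpha^\beta_{q_1q_2q}$ is a weighted count of pairs of broken lines for $q_1$ and $q_2$. The two lines end at a general point near $q$, their final exponents add up to $q$, and their classes add up to $\beta$. The weight of a broken line is a product, over its bends, of coefficients of positive powers of wall functions. Its class is a sum with two kinds of terms: a positive multiple of $[D_i]$ for each crossing of $\rho_i$, and a non-empty sum of $\mathbb A^1$-classes for each bend \cite[Definitions 2.16 and 3.3]{GHK}. An $\mathbb A^1$-class is nonzero and effective, and has non-negative degree on every $D_i$.

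The constants are invariant under deformation of $(Y,D)$ \cite[Lemma 3.9]{GHK}. If $\tau\colon Y'\to Y$ is a sequence of corner blow-ups, then by \cite[\S6.2]{GHK}
\begin{equation}\label{push}
\alpha^\beta_{q_1q_2q}(Y)=\sum_{\tau_*\beta'=\beta}\alpha^{\beta'}_{q_1q_2q}(Y').
\end{equation}

Give $z^\beta$ the \emph{weight} $w(\beta)=(\beta\cdot D_i)_i\in\ZZ^n$. For $q=av_i+bv_{i+1}$ with $a,b\ge0$, give $\vartheta_q$ the weight $w(q)=ae_i+be_{i+1}$. The multiplication rule \eqref{mult} is homogeneous for these weights \cite[Theorem 5.2]{GHK}.

\subsection{Toric models}

\begin{definition}
We call $(Y,D,P)$ \emph{prepared} if the following hold.
\begin{enumerate}
\item We have $n\ge4$, and there is a toric model $\pi\colon(Y,D)\to(\bar Y,\bar D)$ which blows up distinct points. We write $E_{ij}$ for the exceptional curves meeting $D_i$.
\item There is an ample divisor $H=\sum h_i\bar D_i$, with all $h_i>0$, such that $\pi^*H$ is non-negative on $P$ and vanishes exactly on $F=\bigoplus\NN[E_{ij}]$.
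\end{enumerate}
We then put $G=P\setminus F$, a prime ideal of $P$, and $R_l=\Lambda[P]/G^l$.
\end{definition}

\begin{lemma}\label{chooseP}
Suppose (1) holds. Given finitely many nef classes on $Y$, there is a monoid $P$ on which they are all non-negative and such that $(Y,D,P)$ is prepared.
\end{lemma}

\begin{proof}
Choose very ample divisors $H_a$ which span $\Pic\bar Y\otimes\QQ$ and have positive coefficients along all the $\bar D_i$. Put $H=\sum H_a$. The classes $\pi^*H_a$ and $\pi^*H-E_{ij}$ are nef and span $\Pic Y\otimes\QQ$. Let $P$ be the set of classes on which these and the given classes are non-negative. If $\beta\in P$ and $\pi^*H\cdot\beta=0$, then $\pi_*\beta=0$. So $\beta=\sum c_{ij}E_{ij}$, with $c_{ij}=(\pi^*H-E_{ij})\cdot\beta\ge0$.
\end{proof}

For prepared data we shall use the Mumford degeneration of the toric model. Identify $B(\ZZ)$ with $\ZZ^2$ by matching the cones of $B$ with those of the fan of $\bar Y$. Let $\varphi\colon\ZZ^2\to\Pic Y$ be a piecewise linear function with bending parameters $\pi^*[\bar D_i]$. Put $R'=\Lambda[P+F^{\mathrm{gp}}]$ and
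\[
\bar A=\bigoplus_{m\in\ZZ^2}R'y_m,\qquad
y_my_{m'}=z^{\varphi(m)+\varphi(m')-\varphi(m+m')}y_{m+m'} .
\]
Let $h$ be the piecewise linear function with $h(v_i)=h_i$. Its bending parameters are the numbers $H\cdot\bar D_i$. Hence
\[
\deg(z^\beta y_m)=\pi^*H\cdot\beta+h(m)
\]
defines an $\NN$-grading of the finitely generated algebra $\bar A$. The part of degree zero is $\Lambda[F^{\mathrm{gp}}]$. Let $\bar A^\wedge$ be the completion for this grading.

Here are the results we take from \cite{GHK}.

\begin{theorem}[Gross--Hacking--Keel]\label{GHKinput}
Let $(Y,D,P)$ be prepared and $\Lambda=\CC$.
\begin{enumerate}
\item The sums \eqref{mult} are finite modulo $G^l$, and make $A_l=\bigoplus R_l\vartheta_q$ a commutative $R_l$-algebra. We have
\[
A_1=R_1[x_1,\dots,x_n]/(x_ix_j: j\ne i,i\pm1),\qquad
\vartheta_{av_i+bv_{i+1}}=x_i^ax_{i+1}^b .
\]
\item Expansion in broken lines near $\rho_i$ defines algebra homomorphisms
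\[
A_l\to R_l[X_{i-1},X_i^{\pm1},X_{i+1}]\big/
\bigl(X_{i-1}X_{i+1}-z^{[D_i]}X_i^{d_i}f_i\bigr),
\]
which modulo $G$ are the localization at $x_i$. The wall function on $\rho_i$ has the form $f_i=g_i\prod_j(1+z^{[E_{ij}]}X_i^{-1})$ with $g_i\in1+GR_l[X_i^{-1}]$.
\item Let $\bar\fD$ be the consistent scattering diagram in $\RR^2$ generated by the incoming rays $\bigl(\rho_i,\prod_j(1+z^{-[E_{ij}]}y_{v_i})\bigr)$. Its outgoing rays carry the canonical wall functions of $(Y,D)$, with $g_i$ in place of $f_i$ on $\rho_i$.

Let $Q\in\langle v_i,v_{i+1}\rangle$ have irrational slope. Let $\Lift_Q(q)$ be the sum of the final monomials of the broken lines of $\bar\fD$ for $q$ which end at $Q$. These monomials lie in $\bar A$, and $\vartheta_q\mapsto\Lift_Q(q)$ defines algebra homomorphisms
\[
A_l\to(R'/G^lR')[y_{v_i}^{\pm1},y_{v_{i+1}}^{\pm1}].
\]
\end{enumerate}
\end{theorem}

For (1) and (2) see \cite[Constructions 2.14 and 2.27, Theorem 2.28, Lemma 3.15 and Remark 3.18]{GHK}. Consistency with respect to $G$ is supplied there by Corollary 3.16, Lemma 3.19 and the proof of Theorem 3.8. Part (3) is \cite[Theorem 3.25, Lemmas 3.27 and 3.28]{GHK}.

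\begin{lemma}\label{integral}
The constants $\alpha^\beta_{q_1q_2q}$ of any Looijenga pair are integers, and Theorem \ref{GHKinput} holds over every ring $\Lambda$.
\end{lemma}

\begin{proof}
We recall why the wall functions of $\bar\fD$ are integral; see \cite{GHKK} for a stronger statement. The diagram is obtained by substituting monomials into the one generated by the functions $\prod_j(1+t_{ij}z^{v_i})$, with independent variables $t_{ij}$. The latter is constructed order by order \cite[Theorem 1.4]{GPS}. Suppose it is integral and consistent modulo $(t)^l$. Modulo $(t)^{l+1}$, the product of the wall-crossings around the origin is defined over $\ZZ$ and has the form
\[
z^m\mapsto z^m\Bigl(1+\sum_sc_s\langle n_s,m\rangle t^{a_s}z^{m_s}\Bigr).
\]
Here the monomials $t^{a_s}z^{m_s}$ are distinct, and $n_s$ is a primitive normal vector to $m_s\ne0$. Choosing $m$ with $\langle n_s,m\rangle=1$ shows that $c_s\in\ZZ$. The functions added at this stage are $1\pm c_st^{a_s}z^{m_s}$, so the induction continues.

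Thus all broken lines have integer weights. This proves the first assertion for prepared pairs, and deformation invariance and \eqref{push} give it in general. The target in Theorem \ref{GHKinput}(2) has the basis $z^\beta X_i^bX_{i\pm1}^a$ with $a\ge0$. The coefficient of such an element in the image of $\vartheta_q$ is a coefficient of the broken line expansion on the corresponding side of $\rho_i$. So it too is an integer. All the assertions of the theorem are now identities in free $\ZZ$-modules, and they persist under base change.
\end{proof}

\begin{lemma}\label{expansion}
The series $\Lift_Q(q)$ lies in $\bar A^\wedge$ and equals $y_q$ plus terms of higher degree. These series multiply in $\bar A^\wedge$ according to \eqref{mult}.
\end{lemma}

\begin{proof}
The wall functions of $\bar\fD$ are power series with constant term $1$ in the finitely many monomials $z^{-[E_{ij}]}y_{v_i}$, which have positive degree. So each bend raises the degree, and only finitely many broken lines for $q$ contribute in each degree. The unique straight one contributes $y_q$.

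The right side of \eqref{mult} converges in $\bar A^\wedge$, because it is finite modulo each $G^l$. The identity holds in the rings of Theorem \ref{GHKinput}(3). Any given monomial of $\bar A$ is nonzero in these rings for $l\gg0$, and distinct nonzero monomials are linearly independent there. So the identity holds coefficient by coefficient.
\end{proof}

\section{Smoothness of the generic fibre}

From now on $\Lambda$ is a Noetherian integral domain.

\subsection{A homogeneous identity}

Give $x_i$ the weight $e_i$. Let $\cS$ be the subring of $\Lambda[[P]][[x_1,\dots,x_n]]$ consisting of finite sums of homogeneous series. A homogeneous series has at most one term $z^\beta x^a$ for each $\beta$. So $x_i\mapsto\vartheta_{v_i}$ defines a homomorphism $\ev\colon\cS\to\hat A=\varprojlim A_I$.

\begin{theorem}\label{identity}
Let $(Y,D,P)$ be prepared. There are homogeneous elements $s_q$ $(q\in B(\ZZ))$, $\Phi_1,\dots,\Phi_r$ and $\delta$ of $\cS$ with the following properties.
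\begin{enumerate}
\item The weight of $s_q$ is $w(q)$, and $\ev(s_q)=\vartheta_q$, $\ev(\Phi_j)=0$.
\item The series $\delta$ is a nonzero element of $\Lambda[[P]]$. It lies in the ideal of $\cS$ generated by the $\Phi_j$ and the minors of size $n-2$ of the matrix $(\partial\Phi_j/\partial x_i)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $\hat R=\varprojlim R_l$ and $S=\varprojlim R_l[x_1,\dots,x_n]$. These are Noetherian subrings of $\Lambda[[P]]$ and $\Lambda[[P]][[x]]$ respectively. In particular $\hat R$ is a domain. We use the following fact: a map to a flat module which is an isomorphism modulo a nilpotent ideal is an isomorphism.

\smallskip
\emph{Step I. The equations.}
The products $\vartheta_{v_i}^a\vartheta_{v_{i+1}}^b$ form a basis of $A_1$, and hence of each $A_l$. Expanding $\vartheta_q$ in this basis defines $s_q\in S$. Expanding $\vartheta_{v_i}\vartheta_{v_j}$ for $j\ne i,i\pm1$ defines relations in $S$ which are congruent to $x_ix_j$ modulo $G$. Call them $\Phi_1,\dots,\Phi_r$. The expansions are unique, so all these elements are homogeneous, and (1) holds.

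By the fact above, $A_l=R_l[x]/(\Phi_1,\dots,\Phi_r)$. Let $\fJ\subset S$ be the ideal generated by the $\Phi_j$ and the minors of size $n-2$. Its image in $A_l$ is $\Fitt_2\Omega_{A_l/R_l}$.

\smallskip
\emph{Step II. Away from the vertex} (compare \cite[Lemma 4.5]{GHK}).
The target in Theorem \ref{GHKinput}(2) is flat over $R_l$, so it is isomorphic to $A_l[\vartheta_{v_i}^{-1}]$. Its equation is $X_{i-1}X_{i+1}=z^{[D_i]}\epsilon\,b_i(X_i)$, where $\epsilon$ is a unit of $R_l[X_i^{\pm1}]$ and $b_i(X)=\prod_j(X+z^{[E_{ij}]})$. The Fitting ideal of this hypersurface contains $X_{i\pm1}$, and therefore $z^{[D_i]}b_i$ and $z^{[D_i]}b_i'$. So it contains $z^{[D_i]}$ times the discriminant of $b_i$. Put
\[
g=\prod_iz^{[D_i]}\prod_{j\ne j'}\bigl(z^{[E_{ij}]}-z^{[E_{ij'}]}\bigr).
\]
This is a nonzero element of $\Lambda[P]$, and
\begin{equation}\label{away}
g\in\fJ\cdot R_l[x][x_i^{-1}]\qquad\text{for all }i,l .
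\end{equation}

\smallskip
\emph{Step III. At the vertex} (compare \cite[Proposition 4.3]{GHK}).
Put $R'_l=R'/G^lR'$. By Lemma \ref{expansion}, $x_i\mapsto\Lift_Q(v_i)$ defines a homomorphism
\begin{equation}\label{compare}
R'_l[[x]]/(\Phi_1,\dots,\Phi_r)\to\bar A^\wedge/G^l\bar A^\wedge .
\end{equation}
Modulo $G$, the two sides have topological bases over $\Lambda[F^{\mathrm{gp}}]$ given by the $x_i^ax_{i+1}^b$ and the $y_m$. The map sends $x_i^ax_{i+1}^b$ to $y_{av_i+bv_{i+1}}$ plus terms of higher degree. So it is bijective modulo $G$. The target is a completion of a flat Noetherian $R'_l$-algebra, and hence is flat. Thus \eqref{compare} is an isomorphism. It respects the adic topologies, which on both sides are defined by the kernel of the map to $\Lambda[F^{\mathrm{gp}}]$. It therefore identifies the Fitting ideals of the modules of continuous differentials over $R'_l$.

After inverting all the $z^\beta$, the algebra $\bar A$ is the coordinate ring of a two-dimensional torus over $\Lambda[\Pic Y]$. So $z^\gamma\in\Fitt_2\Omega_{\bar A/R'}$ for some $\gamma\in P$. It follows that $z^\gamma\in\fJ\cdot R'_l[[x]]$ for every $l$.

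Let $\fp=(G,x_1,\dots,x_n)\subset S$. This ideal is prime, with quotient $\Lambda[F]$. The map $S\to S_\fp/\fp^lS_\fp$ factors through $R'_l[[x]]$. By Krull's intersection theorem $z^\gamma\in\fJ S_\fp$. That is,
\begin{equation}\label{atvertex}
uz^\gamma\in\fJ\qquad\text{for some }u\in S\setminus\fp .
\end{equation}

\smallskip
\emph{Step IV. Combining the two.}
Let $\cN$ be the submodule of $S/\fJ$ generated by $gz^\gamma$. Let $S_i$ be the $G$-adic completion of $S[x_i^{-1}]$. Ideals of $S_i$ are closed, so \eqref{away} gives $g\in\fJ S_i$. Since $S_i$ is flat over $S$, we get $\cN\otimes_SS_i=0$. Reducing modulo $G$, we see that a power of $x_i$ kills $\cN/G\cN$. This holds for all $i$, so $\cN/G\cN$ is a finite $\Lambda[F]$-module. As $\cN$ is $G$-adically separated, it is a finite $\hat R$-module.

Now tensor $\cN/G\cN$ with the fraction field of $\Lambda[F]$. On the resulting vector space, $u$ acts as a nonzero scalar plus a nilpotent operator. By \eqref{atvertex} it also acts as zero. So the vector space is zero. By Nakayama's lemma at the prime $G\hat R$, some nonzero $u'\in\hat R$ kills $\cN$. Thus $u'gz^\gamma$ is a nonzero element of $\fJ\cap\hat R$.

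Write $u'gz^\gamma$ as a combination of the homogeneous generators of $\fJ$. Choose a weight in which it has a nonzero component $\delta$, and take the component of this weight on both sides. This gives (2).
\end{proof}

\subsection{Proof of Theorem \ref{main1}}\label{proof1}

Choose corner blow-ups $\tau\colon(Y',D')\to(Y,D)$ such that $Y'$ has a toric model and $D'$ has $n'\ge4$ components. Move the centres of the toric model into very general position. This deforms both pairs without changing the structure constants. By semicontinuity it can only shrink the sets of effective classes. The monoid $P$ is cut out by finitely many nef classes. Applying Lemma \ref{chooseP} to their pull-backs, we find $P'$ with $\tau_*P'\subset P$ such that $(Y',D',P')$ is prepared. Let $s_q$, $\Phi_j$, $\delta'$ be given by Theorem \ref{identity}.

We claim that the substitution $z^{\beta'}\mapsto z^{\tau_*\beta'}$ can be made in any homogeneous series, of weight $\chi$ say. Write $\tau^*D=\sum\mu_jD'_j$, where all $\mu_j>0$. A term $z^{\beta'}x^a$ with $\tau_*\beta'=\beta$ satisfies
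\begin{equation}\label{finite}
\sum\mu_ja_j+D\cdot\beta=\sum\mu_j\chi_j .
\end{equation}
For fixed $\beta$ this leaves finitely many $a$. Moreover $\beta'$ is determined by $\beta$ and by $w(\beta')=\chi-a$, because $\ker\tau_*$ is spanned by a negative definite set of components of $D'$. This proves the claim, and shows that a homogeneous series becomes a polynomial in $x$ modulo $I$. The same argument applies to homogeneous series in the $z^{\beta'}\vartheta_q$. These specialize to elements of $A_I$, and the specialization is multiplicative by \eqref{push}.

Consider the map $R_I[x_1,\dots,x_{n'}]\to A_I$ given by $x_j\mapsto\vartheta_{v'_j}$. It sends the specialization of $s_q$ to $\vartheta_q$, so it is surjective. Its kernel contains the specializations of the $\Phi_j$. Their Jacobian minors of size $n'-2$ therefore lie in $\Fitt_2\Omega_{A_I/R_I}$, and so does the specialization $\delta$ of $\delta'$. Finally $\delta\ne0$, because $\tau_*$ is injective on the classes of a fixed weight.
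\qed

\begin{corollary}\label{positive}
Suppose the matrix $(D_i\cdot D_j)$ is not negative semi-definite. Then the algebraic mirror family over $\Spec\Lambda[\NE(Y)]$ of \cite[Corollary 6.11]{GHK} has smooth generic fibre.
\end{corollary}

\begin{proof}
The family is obtained by a dominant base change from that of a very general deformation, so we may assume that $(Y,D)$ is very general. Then no curve is disjoint from $D$. By \cite[Lemma 6.9]{GHK} we may take $P=\NE(Y)$, and there is an ample divisor $W$ which is effective with support $D$. Use $W$ in place of $D$ in \eqref{finite}. There are now only finitely many pairs $(a,\beta)$. So the identity of Theorem \ref{identity} specializes to an identity of polynomials.
\end{proof}

\section{Looijenga's conjecture: sufficiency}

We prove (1)$\Rightarrow$(2) in Theorem \ref{main2}. Fix a complete discrete valuation ring $V$ with residue field $k$ and uniformizer $t$. By the proof of Lemma \ref{types}, there is a complex Looijenga pair $(Y,D)$ such that $D$ is a corner blow-up of the dual cycle, $n\ge4$, and $Y$ has a toric model with distinct centres. Then $D$ is negative definite, $B\setminus\{0\}=C/\Gamma$, and $\cA_0\cong k[[C\cap M]]^\Gamma$ by Proposition \ref{taut}.

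\subsection{Choice of an arc}

Let $U_1,\dots,U_b$ be ample classes spanning $\Pic Y\otimes\QQ$. For each $a$ there is a unique $\QQ$-divisor $W_a$ supported on $D$ such that $L_a=U_a+W_a$ is orthogonal to all the $D_i$. Since $D$ is negative definite, the coefficients of $W_a$ are positive. Hence $L_a$ is nef. After scaling we may assume that $W_a$ is integral.

By Lemma \ref{chooseP}, choose $P$ so that $(Y,D,P)$ is prepared and all $U_a$ and $L_a$ are non-negative on $P$. Apply Theorem \ref{identity} with $\Lambda=V$.

The $L_a$ and the $D_i$ together span $\Pic Y\otimes\QQ$. So a class of given weight is determined by the numbers $L_a\cdot\beta$. Therefore the substitution $z^\beta\mapsto\prod u_a^{L_a\cdot\beta}$ turns $\delta$ into a nonzero element of $V[[u_1,\dots,u_b]]$. A nonzero series in one variable has only finitely many zeros in $tV$. Treating the variables one at a time, we find positive integers $c_a$ such that this element does not vanish at $u_a=t^{c_a}$. Put
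\[
U=\sum c_aU_a,\qquad W=\sum c_aW_a,\qquad L=U+W .
\]
Write $\spe$ for the substitution $z^\beta\mapsto t^{L\cdot\beta}$. By construction $\spe(\delta)\ne0$ in $V$.

\subsection{The cusp family}

Write $W=\sum a_iD_i$. Put $|\chi|=\sum a_i\chi_i$ for $\chi\in\ZZ^n$, and $|q|=|w(q)|$ for $q\in B(\ZZ)$. Then $|q|>0$ for $q\ne0$, and only finitely many $q$ have $|q|$ below a given bound. Define
\[
\cA=\prod_{q\in B(\ZZ)}V\vartheta_q .
\]
Filter $\cA$ by giving $t^j\vartheta_q$ the order $j+|q|$. Filter $V[[x_1,\dots,x_n]]$ by giving $t^jx^a$ the order $j+|a|$. Both filtrations are complete.

The key observation is that $\spe$ takes a monomial $z^\beta\vartheta_q$ or $z^\beta x^a$ of weight $\chi$ to an element of order
\begin{equation}\label{order}
L\cdot\beta+|\chi|-W\cdot\beta=|\chi|+U\cdot\beta .
\end{equation}
Now $U\cdot\beta\ge0$ on $P$, and only finitely many $\beta\in P$ have $U\cdot\beta$ below a given bound. So $\spe$ is defined and continuous on the homogeneous elements of weight $\chi$ in $\hat A$ and in $\cS$. It takes them to elements of order at least $|\chi|$ in $\cA$ and $V[[x]]$ respectively.

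In particular $\spe(\vartheta_{q_1}\vartheta_{q_2})$ has order at least $|q_1|+|q_2|$. These elements therefore define a continuous $V$-bilinear product on $\cA$. The map $\spe$ is multiplicative by continuity, so the product is commutative and associative.

\begin{lemma}\label{central}
There is an isomorphism $\cA/t\cA\cong k[[C\cap M]]^\Gamma$.
\end{lemma}

\begin{proof}
We have $L\cdot D_i=0$ for all $i$. An $\mathbb A^1$-class $\beta$ has $W\cdot\beta\ge0$, so $L\cdot\beta\ge U\cdot\beta>0$. By \S\ref{brokensection}, the broken lines which contribute modulo $t$ are exactly those which do not bend, and each contributes with coefficient $1$.

Lift the endpoint to a point $\tilde z\in C$. The straight broken lines for $q_i$ are the images of the rays $\tilde z+\RR_{\ge0}\tilde q_i$, where $\tilde q_i\in C\cap M$ runs over the lifts of $q_i$. The final exponent of such a line is $\tilde q_i$; see \cite[Example 2.18]{GHK}. So modulo $t$, the coefficient of $\vartheta_q$ in $\vartheta_{q_1}\vartheta_{q_2}$ is the number of pairs of lifts with $\tilde q_1+\tilde q_2=\tilde q$, for a fixed lift $\tilde q$. This is the multiplication rule of the orbit sums $\sum_{\tilde q\mapsto q}z^{\tilde q}$. Together with $1$, these form a topological basis of $k[[C\cap M]]^\Gamma$.
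\end{proof}

\begin{proof}[Proof of (1)$\Rightarrow$(2)]
Since $|v_i|>0$, there is a continuous homomorphism $V[[x]]\to\cA$ with $x_i\mapsto\vartheta_{v_i}$. It sends $\spe(s_q)$, which has order at least $|q|$, to $\vartheta_q$. So it is surjective, and $\cA$ is a complete Noetherian local ring. It is torsion free over $V$, and hence flat. Its closed fibre is $\cA_0$ by Lemma \ref{central}.

The kernel of $V[[x]]\to\cA$ contains the elements $\spe(\Phi_j)$. So their Jacobian minors of size $n-2$ lie in the second Fitting ideal of the continuous differentials of $\cA/V$. Applying $\spe$ to the identity in Theorem \ref{identity}(2), we see that this ideal contains $\spe(\delta)$. That element is a unit times a power of $t$.
\end{proof}

\section{Looijenga's conjecture: necessity}

It remains to prove (3)$\Rightarrow$(1). Let $\cA$ and $t$ be as in (3). Put $X=\Spec\cA$ and $X_0=\Spec\cA_0$, and let $x$ be the closed point. By Proposition \ref{taut}, $X$ is a Gorenstein scheme of dimension three. Both $X$ and $X_0$ are regular away from $x$, so $X$ is normal. It is excellent and has a dualizing complex. We use the terminology of \cite{Ko13} for singularities of pairs.

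\subsection{A dlt model}

\begin{theorem}[Koll\'ar]\label{dlt}
There is a projective birational morphism $f\colon Z\to X$, with $Z$ normal, which has the following properties. Let $S_0$ be the strict transform of $X_0$, let $S_1,\dots,S_r$ be the exceptional prime divisors, and put $\Delta=\sum_{a\ge0}S_a$. Then $(Z,\Delta)$ is dlt and $K_Z+\Delta$ is $f$-nef. The divisors $S_1,\dots,S_r$ are $\QQ$-Cartier, and some linear combination of them is $f$-ample.
\end{theorem}

This is the output of the minimal model program of \cite[Theorems 2 and 9]{Ko21}, run from a log resolution with an ample exceptional divisor \cite{KW}. See also \cite[\S5]{Ar}. There is no restriction on the residue characteristic: the only flips which occur are of the special kind constructed in all characteristics in \cite{HW,BMP,TY}.

By the negativity lemma, the ample exceptional divisor has negative coefficients, and the exceptional locus of $f$ is $S_1\cup\dots\cup S_r$.

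\begin{lemma}\label{crepant}
We have $f^{-1}(x)=S_1\cup\dots\cup S_r$ and $K_Z+\Delta\sim0$. The divisor $S_0$ is $\QQ$-Cartier. The pair $(Z,\Delta)$ is snc at the generic points of $S_a\cap S_b$ for $a\ne b$.
\end{lemma}

\begin{proof}
Write $K_Z+\Delta+\Xi=f^*(K_X+X_0)\sim0$, with $\Xi$ exceptional. The negativity lemma gives $\Xi\ge0$. So every exceptional $S_a$ has discrepancy at most $-1$, and hence lies over $x$. We have $r\ge1$, since otherwise $(X,X_0)$ would be plt and $X_0$ would be klt by adjunction. This proves the first assertion. Write
\[
\dv(t)=\sum_{a\ge0}m_aS_a,\qquad m_0=1 .
\]
This shows that $S_0$ is $\QQ$-Cartier. Hence $S_a\cap S_b$ has pure codimension two. Localizing at one of its generic points gives a dlt surface pair with two boundary components through the closed point. Such a pair is snc \cite[Theorem 2.31]{Ko13}.

Suppose $\Xi\ne0$. Since $-\Xi$ is $f$-nef, the support of $\Xi$ contains $f^{-1}(x)$. By adjunction, a component of $S_0\cap f^{-1}(x)$ then has discrepancy less than $-1$ over $X_0$. This is impossible, as $X_0$ is log canonical.
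\end{proof}

We call the components of the $S_a\cap S_b$ \emph{double curves}. They are projective curves over $k$. A \emph{triple point} is a point lying on three of the $S_a$. Let $\bar S_a$ be the normalization of $S_a$. Let $\Theta_a\subset\bar S_a$ be the sum of the curves lying over double curves. Each of these maps birationally to its image.

\begin{lemma}\label{surface}
Let $(S,\Theta)$ be an excellent dlt surface pair with $\Theta$ reduced and $K_S+\Theta$ Cartier. Then the pair is snc along $\Theta$, and $S$ has only Du Val singularities elsewhere.
\end{lemma}

\begin{proof}
Work near a point where the pair is not snc. Let $\mu$ be the minimal resolution, and let $\Theta'$ be the strict transform of $\Theta$. Write $K+\Theta'+\Xi=\mu^*(K_S+\Theta)$. The divisor $\Xi$ is effective, because $K+\Theta'$ is $\mu$-nef. It is integral, and its coefficients are less than $1$. So $\Xi=0$. Thus every exceptional curve has $K$-degree zero and is disjoint from $\Theta'$. In particular $S$ is regular along $\Theta$. A singular point of $\Theta$ is then a log canonical centre, so the pair is snc there as well.
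\end{proof}

\begin{proposition}\label{structure}
\begin{enumerate}
\item We have $K_{\bar S_a}+\Theta_a\sim0$, and $(\bar S_a,\Theta_a)$ satisfies the conclusion of Lemma \ref{surface}. The nodes of $\Theta_a$ correspond bijectively to the triple points on $S_a$. At these points $(Z,\Delta)$ is snc.
\item The pair $(\bar S_0,\Theta_0)$ is obtained by corner blow-ups from the minimal resolution of $X_0$ with its exceptional cycle.
\item For $a\ge1$, the minimal resolution of $(\bar S_a,\Theta_a)$ is a Looijenga pair over $k$. There is a Weil divisor $N_a$ on $\bar S_a$ such that
\begin{equation}\label{normalbundle}
m_aN_a+\sum_{b\ne a}m_bS_b|_{\bar S_a}\sim0 .
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The different of $\Delta-S_a$ on $\bar S_a$ is effective. It is integral, since $K_Z+\Delta$ is Cartier. By the easy direction of adjunction \cite[Lemma 4.8]{Ko13}, it defines a log canonical pair, and each log canonical centre of this pair maps onto one of $(Z,\Delta)$. The latter centres meet the snc locus. Hence the different equals $\Theta_a$, the pair $(\bar S_a,\Theta_a)$ is dlt, and each node of $\Theta_a$ maps to a triple point in the snc locus. Lemma \ref{surface} now applies.

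Conversely, let $y\in S_a\cap S_b\cap S_c$ with $a,b,c$ distinct. The inverse images of $S_b$ and $S_c$ in $\bar S_a$ are unions of components of $\Theta_a$, and they have no component in common. So every point over $y$ is a node.

(2) The map $\bar S_0\to X_0$ is an isomorphism away from $x$, and its exceptional locus is $\Theta_0$. By (1), $\bar S_0$ is regular and all the exceptional curves have discrepancy $-1$. Starting from the minimal resolution, only blow-ups of nodes produce such curves.

(3) Suppose $\Theta_a$ is a cycle and $S_b$ meets $S_a$, where $b\ge1$ and $b\ne a$. A common double curve contains a triple point, so $\Theta_b$ has a node. By adjunction, each component of $\Theta_b$ which contains a node is rational and contains exactly two. Hence $\Theta_b$ contains a cycle. By Lemma \ref{rational}, the surface $\bar S_b$ is rational and $\Theta_b$ is this cycle. Since $\Delta$ is connected, the first assertion follows from (2) by induction.

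Apply Lemma \ref{surface} to the localization of $(Z,\Delta)$ at the generic point of a curve in $S_a$. It shows that $Z$ is regular at all but finitely many points of $S_a$. So $\cO_Z(S_a)$ restricts to a line bundle on the complement of a finite subset of $\bar S_a$. Let $N_a$ be the corresponding Weil divisor. Restricting $\dv(t)$ gives \eqref{normalbundle}.
\end{proof}

\subsection{The dual complex}

Let $\cD$ be the cell complex with a vertex for each $S_a$, an edge for each double curve, and a triangle for each triple point. By Proposition \ref{structure}, every edge lies on two triangles and the link of every vertex is a circle. So $\cD$ is a closed connected surface.

In characteristic zero, statements like the next one are part of the theory of dual complexes of Calabi--Yau pairs \cite{KX}. Here the ample divisor provides a Morse function without saddle points.

\begin{lemma}\label{sphere}
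The surface $\cD$ is a sphere.
\end{lemma}

\begin{proof}
Choose an $f$-ample $\QQ$-divisor $\sum h_am_aS_a$ with $h_0=0$ and with $h_1,\dots,h_r$ negative and distinct. Call $h_a$ the height of the vertex $a$. Fix $a\ge1$. Subtracting $h_a\dv(t)$ and restricting to $\bar S_a$, we find that
\[
\sum_{b\ne a}(h_b-h_a)m_bS_b|_{\bar S_a}=\Theta^+-\Theta^-
\]
is ample. Here $\Theta^+$ and $\Theta^-$ are effective. The components of $\Theta^+$ correspond to the edges going up from $a$, and those of $\Theta^-$ to the edges going down.

Ampleness gives $\Theta^+\ne0$. Suppose $\Theta^+=\Theta'+\Theta''$, with nonzero effective summands having disjoint supports. Then
\[
(\Theta')^2=\Theta'\cdot(\Theta^+-\Theta^-)+\Theta'\cdot\Theta^->0,
\]
and likewise $(\Theta'')^2>0$. This contradicts the Hodge index theorem. So the support of $\Theta^+$ is either a chain or the whole cycle.

Compute the Euler characteristic by assigning each cell to its lowest vertex. The vertex $0$ contributes $1$. A vertex $a\ge1$ contributes $1$, minus the number of components of $\Theta^+$, plus the number of nodes of its support. This is $0$ for a chain and $1$ for the whole cycle. The second case occurs at the lowest vertex of $\cD$. Hence $\chi(\cD)\ge2$.
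\end{proof}

The following construction is familiar for reduced fibres \cite{En18}. For fibres with multiplicities in characteristic zero, compare \cite{NXY}.

\begin{construction}\label{affine}
To a triangle $\tau$ with vertices $a,b,c$ attach the lattice $M_\tau=\ZZ e_a\oplus\ZZ e_b\oplus\ZZ e_c$. Let $\mu$ be the linear form on it with $\mu(e_a)=m_a$, $\mu(e_b)=m_b$ and $\mu(e_c)=m_c$.

Let $\tau'$, with vertices $a,b,c'$, be the adjacent triangle along the edge of a double curve $C\subset S_a\cap S_b$. Let $-d_{ab}$ and $-d_{ba}$ be the self-intersection numbers of the curves over $C$ in $\bar S_a$ and $\bar S_b$ respectively. Identify $M_\tau$ with $M_{\tau'}$ by the relation
\begin{equation}\label{glue}
e_c+e_{c'}=d_{ab}e_b+d_{ba}e_a .
\end{equation}
Distinct components of $\Theta_a$ lying over $S_b$ are disjoint, so $S_b\cdot C=-d_{ab}$. Similarly $S_a\cdot C=-d_{ba}$. The equation $\dv(t)\cdot C=0$ therefore says that \eqref{glue} respects $\mu$. Since $m_0=1$ and $\cD$ is connected, $\mu$ is surjective on every $M_\tau$. In other words,
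\begin{equation}\label{coprime}
\gcd(m_a,m_b,m_c)=1\quad\text{for every triangle.}
\end{equation}

Let $\nu$ be twice the least common multiple of all the $m_a$. Realize $\tau$ as the lattice triangle in the plane $\mu=\nu$ with vertices $(\nu/m_a)e_a$, $(\nu/m_b)e_b$ and $(\nu/m_c)e_c$. Then \eqref{glue} defines an integral affine structure on $\cD$ away from its vertices.

Modulo $e_a$, the relation \eqref{glue} is the relation \eqref{fanrel} for the cycle $\Theta_a$. So projection along $e_a$ identifies a neighbourhood of the vertex $a$ with a neighbourhood of the origin in the tropicalization $B_a$ of $\Theta_a$. The lattice of integral tangent vectors of $\cD$ is $\ker\mu$. In the cone $\langle e_b,e_c\rangle$ of $B_a$ it maps isomorphically to
\begin{equation}\label{sublattice}
\{ie_b+je_c: im_b+jm_c\equiv0\bmod m_a\}.
\end{equation}
For $a=0$ this is the whole lattice.
\end{construction}

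\subsection{Passage to characteristic zero}

The sublattice \eqref{sublattice} corresponds to a cyclic cover of $\bar S_a$ of degree $m_a$. That cover may be inseparable, so we lift the surface first.

\begin{lemma}\label{cover}
Let $a\ge1$. Subdivide the cones of $B_a$ into cones which are unimodular for the lattice \eqref{sublattice}. The integers attached to the rays of this subdivision by \eqref{fanrel} form the type of a complex Looijenga pair.
\end{lemma}

\begin{proof}
Write $m=m_a$ and $\Theta_a=\sum C_j$. Let $n_j$ be the multiplicity $m_b$ of the other component $S_b$ containing the image of $C_j$. Let $Z_1,\dots,Z_s$ be the exceptional curves of the minimal resolution of $\bar S_a$. By \eqref{normalbundle}, the class of $\sum n_jC_j$ is divisible by $m$ modulo the classes of the $Z_i$.

Apply Lemma \ref{lifting} and contract the lifted $(-2)$-curves. We obtain a projective complex surface $S$ with an anticanonical cycle $\Theta=\sum C_j$ of the same type as $\Theta_a$. It is smooth along $\Theta$ and has only Du Val singularities. There are a Weil divisor $N$ and a rational function $u$ on $S$ with $\dv(u)=\sum n_jC_j+mN$.

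Let $S'\to S$ be the normalized cover defined by an $m$-th root of $u$, and let $\Theta'$ be the reduced inverse image of $\Theta$. The cover is \'etale over the smooth locus of $S\setminus\Theta$. So $K_{S'}+\Theta'\sim0$, and $S'\setminus\Theta'$ has only Du Val singularities.

Near a node of $\Theta$ the cover is analytically the normalization of $w^m=x^{n_j}y^{n_{j+1}}$. By \eqref{coprime} there is just one point over the node. The cover there is the toric surface defined by the same cone and the lattice \eqref{sublattice}. It follows that $S'$ is connected and that the inverse image of each $C_j$ is irreducible. This inverse image is rational, being a cover of $\mathbb P^1$ branched over at most two points.

Resolve the Du Val points minimally, and resolve the toric points according to the given subdivision. The result is a smooth projective surface $Y$ with an anticanonical cycle. The components $D_v$ of the cycle are indexed by the primitive generators $v$ of the rays of the subdivision. By Lemma \ref{rational} this is a Looijenga pair.

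It remains to check that $v_-+v_+=-(D_v^2)v$, where $v_\pm$ are the neighbours of $v$. This is standard toric geometry if $v$ is interior to a cone of $B_a$. Suppose instead that $v$ lies on the ray of $C_j$. Choose an integral piecewise linear function $\psi$ on the original fan which is linear across this ray and has $\psi(v)\ne0$. The corresponding divisor on $S$ has degree zero on $C_j$. Its pull-back to $Y$ is $\sum_{v'}\psi(v')D_{v'}$, and this has degree zero on $D_v$. Hence $\psi(v_-+v_+)=-(D_v^2)\psi(v)$. Since $v_-+v_+$ is a multiple of $v$, the claim follows.
\end{proof}

We use the complex theory in the following form.

\begin{theorem}[Friedman--Miranda, Looijenga]\label{FM}
Consider a triangulation of the $2$-sphere, with loops and multiple edges allowed. Suppose an integer $d_e$ is attached to each oriented edge, with $d_e+d_{\bar e}=2$ for opposite orientations. Suppose that the integers on the edges leaving one vertex form the type of a minimal negative definite cycle $E$. Suppose that at every other vertex they form the type of a complex Looijenga pair. Then the cycle dual to $E$ is the boundary of a complex Looijenga pair.
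\end{theorem}

Indeed, glue the given pairs and the hyperbolic Inoue surface containing $E$ according to the triangulation. The result is a Type III anticanonical pair in the sense of \cite[Definition 2.8]{En18}. The complex cusp with cycle $E$ is then smoothable by \cite[Theorem 2.5]{FM83}; see \cite[Theorem 2.9]{En18}. The conclusion follows from Looijenga's theorem \cite{L81}; see \cite[Corollary 2.2]{En18}.

\begin{proof}[Proof of (3)$\Rightarrow$(1)]
Subdivide each triangle of Construction \ref{affine} into \emph{basic} triangles, that is, lattice triangles of area $1/2$. Every lattice point is then a vertex, so the subdivisions agree along the edges. The corners at the vertex $0$ are unimodular, and we choose the subdivision so that they are not divided. The edge of $\cD$ from $0$ to $b$ has lattice length $\nu/m_b\ge2$. So all the neighbours of $0$ in the new triangulation are nonsingular points of the affine structure.

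Attach to each oriented edge $e$ the integer $d_e$ defined by \eqref{fanrel} at its initial vertex. Consider an edge from $v$ to $v'$, and let $c,c'$ be the opposite vertices of the two adjacent triangles. The relation $(c-v)+(c'-v)=d(v'-v)$ is equivalent to $(c-v')+(c'-v')=(2-d)(v-v')$. Hence $d_e+d_{\bar e}=2$.

At a nonsingular vertex the $d_e$ form the type of a toric pair. At a vertex $a\ge1$ of $\cD$ they form the type of a complex Looijenga pair, by Lemma \ref{cover}. At the vertex $0$ they form the type of $\Theta_0$. By Proposition \ref{structure}(2), this is a corner blow-up of the exceptional cycle $E$ of the cusp.

If $\Theta_0$ is not minimal, some edge leaving $0$ has $d_e=1$. The two triangles along this edge form a parallelogram. Replace the edge by the other diagonal. The triangles remain basic, and the type at $0$ changes by a corner blow-down. The only other vertices affected are nonsingular, so their types are still toric. After finitely many such moves the type at $0$ is that of $E$.

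By Lemma \ref{sphere} and Theorem \ref{FM}, the dual cycle is the boundary of a complex Looijenga pair. By Lemma \ref{types}, the same holds over $k$. This completes the proof of Theorem \ref{main2}.
\end{proof}

\begin{thebibliography}{BBKW}

\bibitem[Ar]{Ar} E.~Arvidsson, On a vanishing theorem for birational morphisms of threefolds in positive and mixed characteristics, arXiv:2302.04420.

\bibitem[BBKW]{BBKW} F.~Bernasconi, I.~Brivio, T.~Kawakami, J.~Witaszek, Lifting globally $F$-split surfaces to characteristic zero, arXiv:2205.01779.

\bibitem[BMP+]{BMP} B.~Bhatt, L.~Ma, Z.~Patakfalvi, K.~Schwede, K.~Tucker, J.~Waldron, J.~Witaszek, Globally $+$-regular varieties and the minimal model program for threefolds in mixed characteristic, Publ. Math. IH\'ES 138 (2023), 69--227.

\bibitem[En18]{En18} P.~Engel, Looijenga's conjecture via integral-affine geometry, J. Differential Geom. 109 (2018), 467--495.

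\bibitem[EF]{EF} P.~Engel, R.~Friedman, Smoothings and rational double point adjacencies for cusp singularities, arXiv:1609.08031.

\bibitem[Fr90]{Fr90} E.~Freitag, Hilbert modular forms, Springer, 1990.

\bibitem[FM83]{FM83} R.~Friedman, R.~Miranda, Smoothing cusp singularities of small length, Math. Ann. 263 (1983), 185--212.

\bibitem[GHK]{GHK} M.~Gross, P.~Hacking, S.~Keel, Mirror symmetry for log Calabi--Yau surfaces I, Publ. Math. IH\'ES 122 (2015), 65--168.

\bibitem[GHK15]{GHK15} M.~Gross, P.~Hacking, S.~Keel, Moduli of surfaces with an anti-canonical cycle, Compos. Math. 151 (2015), 265--291.

\bibitem[GHKK]{GHKK} M.~Gross, P.~Hacking, S.~Keel, M.~Kontsevich, Canonical bases for cluster algebras, J. Amer. Math. Soc. 31 (2018), 497--608.

\bibitem[GPS]{GPS} M.~Gross, R.~Pandharipande, B.~Siebert, The tropical vertex, Duke Math. J. 153 (2010), 297--362.

\bibitem[HW]{HW} C.~Hacon, J.~Witaszek, On the relative minimal model program for threefolds in low characteristics, Peking Math. J. 5 (2022), 365--382.

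\bibitem[KT]{KT} T.~Kawakami, T.~Takamatsu, A cusp surface singularity is Frobenius liftable, arXiv:2608.00644.

\bibitem[KY]{KY} S.~Keel, T.~Y.~Yu, The Frobenius structure theorem for affine log Calabi--Yau varieties containing a torus, Ann. of Math. 198 (2023), 419--536.

\bibitem[Ko13]{Ko13} J.~Koll\'ar, Singularities of the minimal model program, Cambridge Tracts in Math. 200, Cambridge University Press, 2013.

\bibitem[Ko21]{Ko21} J.~Koll\'ar, Relative MMP without $\QQ$-factoriality, Electron. Res. Arch. 29 (2021), 3193--3203.

\bibitem[KW]{KW} J.~Koll\'ar, J.~Witaszek, Resolution and alteration with ample exceptional divisor, preprint, 2021.

\bibitem[KX]{KX} J.~Koll\'ar, C.~Xu, The dual complex of Calabi--Yau pairs, Invent. Math. 205 (2016), 527--557.

\bibitem[LZ]{LZ} J.~Lai, Y.~Zhou, Mirror symmetry for log Calabi--Yau surfaces II, arXiv:2201.12703.

\bibitem[L81]{L81} E.~Looijenga, Rational surfaces with an anticanonical cycle, Ann. of Math. 114 (1981), 267--322.

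\bibitem[NXY]{NXY} J.~Nicaise, C.~Xu, T.~Y.~Yu, The non-archimedean SYZ fibration, Compos. Math. 155 (2019), 953--972.

\bibitem[PS]{PS} H.~Park, D.~Shin, Smoothing components of cusp singularities, arXiv:2612.21392.

\bibitem[Sch]{Sch} F.~Sch\"uller, On taut singularities in arbitrary characteristics, arXiv:1303.6128.

\bibitem[TY]{TY} T.~Takamatsu, S.~Yoshikawa, Minimal model program for semi-stable threefolds in mixed characteristic, J. Algebraic Geom. 32 (2023), 429--476.

\end{thebibliography}
\end{document}
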